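\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\van}{\mathrm{van}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}
\title{Specialization of N\'eron--Severi groups over finite fields}
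\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:Y\to X$ be a smooth proper morphism, with $X$ a smooth variety over a finite field. It can happen that every closed fibre has larger geometric Picard number than the generic fibre. The Tate conjecture predicts that this happens exactly when the variable part of $H^2$ has a zero weight for the monodromy group. We prove the existence half of this prediction unconditionally: if there is no zero weight, a set of closed fibres of positive lower density has the generic Picard number. For such families we deduce that projectivity of the closed fibres implies projectivity of the generic fibre, which partly answers a question of Maulik and Poonen. We also obtain a Noether--Lefschetz theorem over $\overline{\F}_p$: every smooth projective threefold, blown up at no more than one point, contains a smooth ample surface with the same Picard number.
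\end{abstract}
\maketitle

\section{Introduction}

\subsection{Conventions}
Let $\F_q$ be a finite field of characteristic $p$, with algebraic closure $\F$, and let $\ell\neq p$ be a prime. The set of closed points of a variety $X$ is $|X|$, and density in $|X|$ means Dirichlet density. Frobenius elements are geometric. For a smooth proper variety $Z$ over a finitely generated field $k$, put
$$\NS(Z)_\Q:=(\NS(Z_{\overline k})\otimes\Q)^{\pi_1(k)}.$$
A \emph{Tate class} is an element of $H^2(Z_{\overline k},\Ql(1))$ fixed by an open subgroup of $\pi_1(k)$. The Tate conjecture $T(Z,\ell)$ says that every Tate class lies in $\NS(Z_{\overline k})\otimes\Ql$.

\subsection{Summary}
A smooth proper family over a field $k$ has a closed fibre with the generic geometric Picard number, provided that $k$ is not algebraic over a finite field. This is due to Andr\'e \cite{And} and Maulik--Poonen \cite{MP} in characteristic zero, and to Ambrosi \cite{Amb} and Christensen \cite{Chr} in characteristic $p$. Over a finite field it is false, as the square of a non-isotrivial family of elliptic curves shows. Its consequences for projectivity and for hyperplane sections are accordingly proved in \cite{MP,Amb} only over the other fields.

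This paper treats finite fields. We show, without assuming the Tate conjecture, that the Picard number does not jump at the closed points where that conjecture predicts no jump. For non-projective families one first discards a proper closed subset of the base. These results complete those of \cite{Amb}, on which they build. They fall short of a full answer to the question of Maulik and Poonen; Section \ref{open} says what is missing.

\subsection{Frobenius-generic points}\label{setting}
Let $X$ be a smooth geometrically connected $\F_q$-variety of positive dimension, with generic point $\eta$. Let $f:Y\to X$ be smooth and proper with geometrically connected fibres. Set
$$V:=H^2(Y_{\overline\eta},\Ql(1)).$$
Let $\Pi^{\geo}\subseteq\Pi\subseteq\GL(V)$ be the images of $\pi_1(X_\F)$ and $\pi_1(X)$, and let $G^{\geo}\subseteq G$ be their Zariski closures. Consider the subspaces
$$V^{\fix}:=V^{G^{\geo}}\ \subseteq\ V^{\fin}:=V^{(G^{\geo})^0}.$$
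By \cite[3.3.9, 3.4.1]{Del}, $V$ is pure of weight $0$ and is a semisimple $G^{\geo}$-module. Since $G^{\geo}$ and $(G^{\geo})^0$ are normal in $G$, both subspaces are $G$-stable and have $G$-stable complements.

For $x\in|X|$, an \'etale path identifies $V$ with $H^2(Y_{\overline x},\Ql(1))$ and gives a Frobenius element $F_x\in\Pi$.

\begin{definition}
A point $x\in|X|$ is \emph{Frobenius-generic} if no eigenvalue of $F_x$ on $V/V^{\fin}$ is a root of unity. It is \emph{arithmetically Frobenius-generic} if $1$ is not an eigenvalue of $F_x$ on $V/V^{\fix}$.
\end{definition}

These notions replace the Galois-generic points of \cite{Amb}. When $G^{\geo}$ is infinite, no closed point of $X$ is Galois-generic, because $\pi_1(x)$ is abelian and $(G^{\geo})^0$ is semisimple \cite[1.3.9]{Del}.

\subsection{N\'eron--Severi generic points}
Specialization gives an inclusion $\NS(Y_{\overline\eta})_\Q\subseteq\NS(Y_{\overline x})_\Q$ of subspaces of $V$ \cite[Proposition 3.6]{MP}. One calls $x$ \emph{$\NS$-generic} if it is an equality. Let $\eta_x$ be the generic point of $X_{k(x)}:=X\otimes_{\F_q}k(x)$. We call $x$ \emph{arithmetically $\NS$-generic} if $\NS(Y_{\eta_x})_\Q=\NS(Y_x)_\Q$. This is the notion of \cite{Amb}, with $x$ regarded as a rational point of $X_{k(x)}$.

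\begin{theorem}\label{main}
There is a dense open $U\subseteq X$, equal to $X$ if $f$ is projective, such that every Frobenius-generic (resp.\ arithmetically Frobenius-generic) point of $U$ is $\NS$-generic (resp.\ arithmetically $\NS$-generic). The converse implications hold at every $x\in|X|$ for which $T(Y_x,\ell)$ is true.
\end{theorem}

Let $T$ be a maximal torus of $G^0$ and put
$$m(f):=\dim\,(V/V^{\fin})^T.$$

\begin{theorem}\label{existence}
\begin{enumerate}
\item If $m(f)=0$, the points that are both Frobenius-generic and $\NS$-generic have lower density at least $1/|\pi_0(G)|$. In particular they have density one if $G$ is connected.
\item If $m(f)>0$, no point is Frobenius-generic. Hence no point $x$ satisfying $T(Y_x,\ell)$ is $\NS$-generic.
\item If some element of $G(\overline{\Q}_\ell)$ has no eigenvalue $1$ on $V/V^{\fix}$, the arithmetically $\NS$-generic points have positive lower density.
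\end{enumerate}
\end{theorem}

For instance, $m(f)=0$ if the centre of $(G^{\geo})^0$ acts non-trivially on each irreducible constituent of $(V/V^{\fin})\otimes\overline{\Q}_\ell$. This covers the standard representations of $\mathrm{SO}_{2n}$, $\mathrm{Sp}_{2n}$ and $\mathrm{SL}_n$. No hypothesis is made on $V^{\fin}$, which may contain Tate classes that are not known to be algebraic.

\subsection{Strategy}
At a Frobenius-generic point, every divisor class of $Y_{\overline x}$ is a Tate class of the generic fibre. We must extend it without using $T(Y_\eta,\ell)$. As in \cite{Amb}, we apply Morrow's crystalline variational Tate theorem, so we have to show that the crystalline class of the divisor is horizontal. The hypothesis on $x$ says that the multiplicities of an eigenvalue on the fibre and on the space of global sections agree. The second multiplicity is the order of a pole of an $L$-function. Both multiplicities are therefore the same in $\ell$-adic and in $p$-adic cohomology.

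\subsection{Applications}

\subsubsection*{Proper families of projective varieties}
Maulik and Poonen ask whether there is a smooth proper family over $\F$ whose closed fibres are projective and whose generic fibre is not \cite[Question 7.4]{MP}. The problem is also left open in \cite{Amb}.

\begin{corollary}\label{projective}
Assume that $m(f)=0$, or that some element of $G(\overline{\Q}_\ell)$ has no eigenvalue $1$ on $V/V^{\fix}$. If $Y_x$ is projective for every $x\in|X|$, then $f$ is projective over a dense open subset of $X$.
\end{corollary}

\subsubsection*{The Tate conjecture in families}
\begin{corollary}\label{tate}
If $x\in|U|$ is Frobenius-generic, then $T(Y_x,\ell)$ and $T(Y_\eta,\ell)$ are equivalent.
\end{corollary}

\subsubsection*{Hypersurface sections}
Let $Z\subseteq\mathbb P^n_{\F_q}$ be a smooth projective geometrically connected threefold. Let $X_d$ be the variety of hypersurfaces of degree $d$ that cut $Z$ in a smooth surface. Write $S_x$ for the surface attached to $x\in|X_d|$, and put $N_d:=b_2(S_{\overline x})-b_2(Z_\F)$.

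\begin{corollary}\label{NL}
Let $d$ be sufficiently large.
\begin{enumerate}
\item For $x$ in a subset of $|X_d|$ of lower density at least $1/2$, the restriction map $\NS(Z_{k(x)})_\Q\to\NS(S_x)_\Q$ is an isomorphism.
\item Suppose that $N_d$ is even. For $x$ in a subset of lower density at least $1/2$, the map $\NS(Z_\F)_\Q\to\NS(S_{\overline x})_\Q$ is an isomorphism, and $T(Z,\ell)$ is equivalent to $T(S_x,\ell)$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{every}
Let $Z$ be a smooth connected projective threefold over $\F$. Let $Z'=Z$ if $b_2(Z)$ is even, and let $Z'$ be the blow-up of $Z$ at any one point otherwise. Then $Z'$ contains smooth ample surfaces $S$ of arbitrarily large degree such that $\Pic(Z')\otimes\Q\to\Pic(S)\otimes\Q$ is an isomorphism.
\end{corollary}

If the Tate conjecture holds, the blow-up cannot in general be avoided (Example \ref{abelian}).

\subsection{Earlier work and remaining questions}\label{open}
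Bounding Picard numbers of closed fibres by monodromy and equidistribution is a well-known method. The closest work is that of de Jong and Katz \cite{dJK}; see also Charles \cite{Cha} for reductions of K3 surfaces over number fields. That method counts Tate classes on the closed fibres. It identifies their Picard number with the generic one when the Tate classes of the generic fibre are known to be algebraic, as for surfaces in $\mathbb P^3$. The contribution of this paper is to remove that condition.

The crystalline input is due to Morrow \cite{Mor}, who also used it, following de Jong, to reduce the Tate conjecture for divisors to surfaces. The comparison of global sections through $L$-functions and the reduction from proper to projective morphisms are taken from \cite{Amb}. For Noether--Lefschetz theorems over fields that are not algebraic over a finite field, see \cite{Ji} and \cite{Amb}.

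We do not prove that the Picard number jumps when $m(f)>0$ without assuming the Tate conjecture. We also do not settle \cite[Question 7.4]{MP} for families that satisfy neither hypothesis of Corollary \ref{projective}.

\subsection{Organization of the paper}
Part \ref{partone} proves the two theorems. Section \ref{ltop} passes from $\ell$-adic to crystalline cohomology, and Section \ref{proofs} extends the divisors and proves the density statements. Part \ref{parttwo} contains the applications: Corollaries \ref{projective} and \ref{tate} in Section \ref{secproj}, and Corollaries \ref{NL} and \ref{every} in Section \ref{sechyp}.

\part{Proof of the main theorems}\label{partone}

\section{From $\ell$ to $p$}\label{ltop}

\subsection{The overconvergent direct image}
Keep the notation of Section \ref{setting}. Write $\mathcal V:=R^2f_*\Ql(1)$, and let $H^2_\crys$ denote rational crystalline cohomology.

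\begin{fact}\label{overconvergent}
There is an overconvergent $F$-isocrystal $\mathcal M$ on $X$ whose underlying $F$-isocrystal is $R^2f_{\crys,*}\mathcal O_{Y/W}(1)\otimes\Q$. For $x\in|X|$ its fibre is $H^2_\crys(Y_x)(1)$. The linear Frobenius of this fibre has the same characteristic polynomial as $F_x$ on $V$, and this polynomial has rational coefficients.
\end{fact}

The first two assertions are in \cite[Section 2.1 and Part 3]{Amb}. The last is proved in \cite{KM} and \cite{CLS}.

For a linear endomorphism $F$ of a finite-dimensional vector space $E$, let $\mu(F,E)$ be the multiplicity of $1$ as a root of its characteristic polynomial.

\begin{lemma}\label{poles}
For the $q$-power Frobenius $F$, one has
$$\mu(F,H^0_{\mathrm{rig}}(X,\mathcal M))=\mu(F,V^{\fix}).$$
\end{lemma}

\begin{proof}
Let $e=\dim X$. By Fact \ref{overconvergent}, $\mathcal V^\vee(e)$ and $\mathcal M^\vee(e)$ are pure of weight $-2e$ and have the same $L$-function $L(t)$. Let $H^i_c$ be the compactly supported cohomology of either one: \'etale cohomology of $X_\F$ in the first case, rigid cohomology in the second. The trace formulas of Grothendieck and of \'Etesse--Le Stum \cite{ES} give
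$$L(t)=\prod_{i=0}^{2e}\det(1-tF\mid H^i_c)^{(-1)^{i+1}}.$$
The weights of $H^i_c$ are at most $i-2e$, by \cite[3.3.1]{Del} and \cite{Ked2}. So the factors with $i<2e$ have neither a zero nor a pole at $t=1$. By Poincar\'e duality (see \cite{Ked1} in the rigid case), $H^{2e}_c$ is dual to $V^{\fix}$, respectively to $H^0_{\mathrm{rig}}(X,\mathcal M)$. Hence both multiplicities equal the order of the pole of $L(t)$ at $t=1$.
\end{proof}

\subsection{Horizontal classes}
Let $x\in X(\F_q)$. Call $z\in\Pic(Y_x)\otimes\Q$ \emph{horizontal} if its crystalline class is the value at $x$ of an element of $H^0(X,R^2f_{\crys,*}\mathcal O_{Y/W})\otimes\Q$.

\begin{proposition}\label{horizontal}
If $x\in X(\F_q)$ is arithmetically Frobenius-generic, every element of $\Pic(Y_x)\otimes\Q$ is horizontal.
\end{proposition}

\begin{proof}
Since $X$ is connected, evaluation at $x$ is a Frobenius-equivariant injection of $H^0:=H^0_{\mathrm{rig}}(X,\mathcal M)$ into $\mathcal M_x$. Fact \ref{overconvergent} and Lemma \ref{poles} give
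$$\mu(F,\mathcal M_x/H^0)=\mu(F_x,V)-\mu(F_x,V^{\fix})=\mu(F_x,V/V^{\fix})=0.$$
The class of a line bundle on $Y_x$ is a Frobenius-fixed element of $\mathcal M_x$. Its image in $\mathcal M_x/H^0$ therefore vanishes. Finally, a section of $\mathcal M$ gives a section of the underlying isocrystal.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{existence}}\label{proofs}

\subsection{Extending horizontal classes}

\begin{fact}[{\cite[Theorem 1.4]{Mor}}]\label{morrow}
Suppose that $f$ is projective. If $x\in X(\F_q)$ and $z\in\Pic(Y_x)\otimes\Q$ is horizontal, there is an element of $\Pic(Y)\otimes\Q$ whose restriction to $Y_x$ has the same crystalline class as $z$.
\end{fact}

Two divisors with the same crystalline class are numerically equivalent, so they have the same image in $\NS(Y_{\overline x})_\Q$. For proper morphisms we use the argument of \cite[Section 3.3]{Amb}.

\begin{lemma}\label{proper}
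There is a dense open $U_0\subseteq X$, equal to $X$ if $f$ is projective, with the following property. Let $\kappa/\F_q$ be finite, let $x\in U_0(\kappa)$, and let $z\in\Pic(Y_x)\otimes\Q$ be horizontal on $X_\kappa$. Then the class of $z$ lies in $\NS(Y_{\overline\eta})_\Q$.
\end{lemma}

\begin{proof}
For projective $f$ this is Fact \ref{morrow} over $\kappa$. In general, apply de Jong's theorem \cite{dJ} to $Y_{\overline\eta}$ and spread out. This gives
\begin{itemize}
\item a dense open $U_0\subseteq X$ and a finite surjective morphism $U'\to U_0$, with $U'$ smooth and connected;
\item a smooth projective morphism $\widetilde Y\to U'$ with geometrically connected fibres;
\item a $U'$-morphism $g:\widetilde Y\to Y\times_XU'$ which on each fibre is an alteration of the same degree $\delta$.
\end{itemize}
Enlarge $\kappa$ so that $x$ lifts to $x'\in U'(\kappa)$, and replace $U'$ with the component of $U'_\kappa$ through $x'$. By functoriality of crystalline cohomology, $g^*z$ is horizontal. By Fact \ref{morrow}, its class is the specialization of some $\widetilde z\in\NS(\widetilde Y_{\overline\eta})_\Q$.

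The push-forward $g_*$ is a morphism of lisse sheaves, compatible with the push-forward of divisors, and $g_*g^*=\delta$. Hence $\delta^{-1}g_*\widetilde z\in\NS(Y_{\overline\eta})_\Q$ specializes to the class of $z$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection*{Step 1: The arithmetic statement}
Let $x\in|U_0|$ be arithmetically Frobenius-generic. Extending the constants to $k(x)$ changes neither $F_x$ nor $V^{\fix}$, so we may assume $x\in X(\F_q)$.

Let $z\in\NS(Y_x)_\Q$. Taking a norm, represent it by an element of $\Pic(Y_x)\otimes\Q$. By Proposition \ref{horizontal} and Lemma \ref{proper}, $z$ lies in $\NS(Y_{\overline\eta})_\Q$. Since $F_x$ fixes $z$ and has no eigenvalue $1$ on $V/V^{\fix}$, we also have $z\in V^{\fix}$. The group $\Pi$ is topologically generated by $\Pi^{\geo}$ and $F_x$, so it fixes $z$. Thus $z\in\NS(Y_\eta)_\Q$.

\subsubsection*{Step 2: The geometric statement}
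Let $X'\to X$ be the connected finite \'etale cover defined by $\Pi\to\pi_0(G)$, followed if necessary by a further finite \'etale cover, so that the geometric monodromy group of $X'$ is $(G^{\geo})^0$. Regard $X'$ as a variety over its field of constants. For the pulled-back family, the space of geometric invariants is $V^{\fin}$. Let $U'_0\subseteq X'$ be the open set given by Lemma \ref{proper}. Choose a dense open $U\subseteq U_0$ whose preimage lies in $U'_0$. If $f$ is projective, take $U=X$.

Let $x\in|U|$ be Frobenius-generic. Choose a finite extension $\kappa/k(x)$ over which $x$ lifts to a point $x'$ of $X'$, and large enough that $\pi_1(\kappa)$ acts trivially on $\NS(Y_{\overline x})$. The Frobenius of the $\kappa$-point $x'$ is a power of $F_x$, up to conjugacy. It therefore has no eigenvalue $1$ on $V/V^{\fin}$. Step 1, applied to $X'$ over $\kappa$, shows that $\NS(Y_{\overline x})_\Q\subseteq\NS(Y_{\overline\eta})_\Q$.

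\subsubsection*{Step 3: The converse}
Assume $T(Y_x,\ell)$. If $x$ is not Frobenius-generic, a power of $F_x$ fixes a non-zero vector $v$ in the $G$-stable complement of $V^{\fin}$. Then $v\in\NS(Y_{\overline x})\otimes\Ql$. On the other hand $\NS(Y_{\overline\eta})_\Q\subseteq V^{\fin}$, since $\Pi$ acts on it through a finite quotient. So $x$ is not $\NS$-generic.

If $x$ is not arithmetically Frobenius-generic, $F_x$ fixes a non-zero vector in the $G$-stable complement of $V^{\fix}$. This vector lies in $\NS(Y_x)_\Q\otimes\Ql$, whereas $\NS(Y_{\eta_x})_\Q\subseteq V^{\fix}$. So $x$ is not arithmetically $\NS$-generic. \qed

\subsection{Proof of Theorem \ref{existence}}
We use a standard form of the Chebotarev theorem.

\begin{lemma}\label{chebotarev}
Let $W$ be a continuous $\Ql$-representation of $\pi_1(X)$, and let $H$ be the Zariski closure of its image. Let $P$ be a conjugation-invariant regular function on $H$. Let $c$ be the proportion of the connected components of $H$ on which $P$ is not identically zero. For every dense open $U\subseteq X$, the set of $x\in|U|$ with $P(F_x)\neq0$ has lower density at least $c$.
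\end{lemma}

\begin{proof}
The image $\Gamma$ of $\pi_1(X)$ is a compact $\ell$-adic Lie group. It meets all components of $H$, in sets of equal Haar measure. An open subgroup of $\Gamma\cap H^0$ is Zariski dense in $H^0$. So on a component where $P$ is not identically zero, the analytic function $P|_\Gamma$ vanishes on no non-empty open set, and its zero locus has measure zero.

Thus $\{P\neq0\}$ is an open conjugation-invariant subset of $\Gamma$ of measure $c$. It is an increasing union of preimages of conjugation-invariant subsets of finite quotients of $\Gamma$. Apply the Chebotarev theorem \cite[Theorem 7]{Ser} to these quotients. The closed points of $X-U$ have density zero.
\end{proof}

Only finitely many roots of unity have degree at most $\dim V$ over $\Ql$. Let $M$ be a common multiple of their orders. Then $x$ is Frobenius-generic if and only if $F_x$ is not a zero of
$$P(g):=\det(g^M-1\mid V/V^{\fin}).$$
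The restriction of $P$ to $T$ is $\prod_\chi(\chi^M-1)$, where $\chi$ runs over the weights of $V/V^{\fin}$, with multiplicity.

If $m(f)=0$, no $\chi$ is trivial, so $P$ is not identically zero on $G^0$. Part (1) follows from Lemma \ref{chebotarev} and Theorem \ref{main}.

Suppose that $m(f)>0$ and let $x\in|X|$. A power of $F_x$ lies in $G^0$, and its semisimple part is conjugate over $\overline{\Q}_\ell$ to an element of $T$. This power has the eigenvalue $1$ on $V/V^{\fin}$. Part (2) follows from the converse in Theorem \ref{main}.

For (3), apply Lemma \ref{chebotarev} to $\det(g-1\mid V/V^{\fix})$ and use Theorem \ref{main}. \qed

\part{Applications}\label{parttwo}

\section{Projectivity and the Tate conjecture}\label{secproj}

\subsection{Proof of Corollary \ref{projective}}
By Theorem \ref{existence}, there is a point $x\in|X|$ which is $\NS$-generic or arithmetically $\NS$-generic. Let $A$ be an ample line bundle on $Y_x$. In both cases its class lies in $\NS(Y_{\overline\eta})_\Q$.

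A proper variety which becomes projective over a finite extension of its ground field is projective, as one sees by taking the norm of an ample line bundle. Moreover, $f$ is projective over a dense open subset as soon as $Y_\eta$ is projective. So we may replace $X$ with a connected finite \'etale cover, and $x$ with a point above it, and assume that $\Pi$ acts trivially on $\NS(Y_{\overline\eta})_\Q$.

A positive multiple of the class of $A$ is then the class of a line bundle on $Y_\eta$. Since $Y$ is regular, this bundle extends to a line bundle $L$ on $Y$. The restriction $L|_{Y_x}$ is numerically equivalent to a positive multiple of $A$, so it is ample. Ampleness is an open condition in proper families. Hence $L$ is relatively ample over a neighbourhood of $x$. \qed

\subsection{Proof of Corollary \ref{tate}}
Let $v\in V$ be a Tate class of $Y_x$, so that a power of $F_x$ fixes $v$. Since $x$ is Frobenius-generic, $v\in V^{\fin}$. The stabilizer of $v$ in $\Pi$ therefore meets $\Pi^{\geo}$ in a subgroup of finite index. Its image in $\Pi/\Pi^{\geo}$ also has finite index, since it is closed and contains a power of $F_x$. So the stabilizer is open, and $v$ is a Tate class of $Y_\eta$.

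Conversely, every Tate class of $Y_\eta$ is a Tate class of $Y_x$. Thus $Y_x$ and $Y_\eta$ have the same Tate classes. By Theorem \ref{main} they also have the same geometric divisor classes. \qed

\section{Hypersurface sections}\label{sechyp}

\subsection{The generic section}
Let $f:\mathcal S\to X_d$ be the universal smooth section of $Z$. The weak and hard Lefschetz theorems give an orthogonal $\pi_1(X_d)$-equivariant decomposition
$$V=H^2(Z_\F,\Ql(1))\oplus V^{\van},\qquad\dim V^{\van}=N_d.$$
The intersection form is non-degenerate on $V^{\van}$, and $\pi_1(X_d)$ preserves it. The following result of Katz sharpens \cite[4.4.1]{Del}.

\begin{fact}[{\cite[Theorem 2.2.4]{Kat}}]\label{katz}
For $d$ sufficiently large, the image of $\pi_1(X_{d,\F})$ is Zariski dense in the full orthogonal group $\mathrm O(V^{\van})$.
\end{fact}

Fix such a $d$, large enough that $N_d\geq3$. Then
$$V^{\fix}=V^{\fin}=H^2(Z_\F,\Ql(1)).$$

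\begin{lemma}\label{generic}
Restriction is an isomorphism $\NS(Z_\F)_\Q\to\NS(\mathcal S_{\overline\eta})_\Q$.
\end{lemma}

\begin{proof}
It is injective by weak Lefschetz. A class in the target lies in $V^{\fin}=V^{\fix}$. So it is represented by a $\Q$-line bundle on the generic fibre of $\mathcal S_\F\to X_{d,\F}$, and this extends to the smooth variety $\mathcal S_\F$.

The variety $\mathcal S_\F$ is open in the incidence variety of points of $Z_\F$ and hypersurfaces of degree $d$, which is a projective bundle over $Z_\F$. Hence $\Pic(\mathcal S_\F)$ is generated by $\Pic(Z_\F)$ and the pull-back of $\mathcal O(1)$ from the space of hypersurfaces. The latter is trivial on the generic fibre.
\end{proof}

\subsection{Proof of Corollary \ref{NL}}
Apply Lemma \ref{chebotarev} with $W=V^{\van}$. The group $H=\mathrm O(V^{\van})$ has two components.

The function $\det(g-1)$ does not vanish at $g=-1$. So the arithmetically Frobenius-generic points have lower density at least $1/2$. By Theorem \ref{main} they are arithmetically $\NS$-generic. Taking Galois invariants in Lemma \ref{generic} gives $\NS(Z_{k(x)})_\Q\simeq\NS(\mathcal S_{\eta_x})_\Q$, and (1) follows.

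If $N_d$ is even, a maximal torus of $\mathrm{SO}(V^{\van})$ fixes no non-zero vector of $V^{\van}$. So $\det(g^M-1)$ is not identically zero on that component, and the Frobenius-generic points have lower density at least $1/2$. At such a point, Theorem \ref{main} and Lemma \ref{generic} give $\NS(Z_\F)_\Q\simeq\NS(S_{\overline x})_\Q$. Moreover $V^{\van}$ contains no non-zero Tate class of $S_x$, so $Z$ and $S_x$ have the same Tate classes. This proves (2). \qed

\subsection{Proof of Corollary \ref{every}}
By construction $b_2(Z')$ is even. Choose a very ample line bundle $L$ on $Z'$, and descend the pair to a finite field. Let $d$ be large and even, and let $S$ be a smooth section of degree $d$. Since $b_1(S)=b_3(S)$, Noether's formula and adjunction give
$$b_2(S)\equiv c_2(S)\equiv K_S^2=d\,(K_{Z'}+dL)^2\cdot L\equiv0\pmod2.$$
So $N_d$ is even, and Corollary \ref{NL}(2) applies. Finally $\Pic\otimes\Q=\NS\otimes\Q$ for smooth projective varieties over $\F$, because the $\F$-points of an abelian variety are torsion. \qed

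\begin{example}\label{abelian}
Let $Z$ be an abelian threefold over $\F$, so that $b_2(Z)=15$. For every smooth ample surface $S\subseteq Z$, the number $K_S^2=S^3=6\chi(\mathcal O_Z(S))$ is even, and hence so is $b_2(S)$. The orthogonal complement of $H^2(Z,\Ql(1))$ in $H^2(S,\Ql(1))$ therefore has odd dimension. Over a finite field of definition, Frobenius acts on it by an isometry, which must have an eigenvalue $\pm1$. If $S$ satisfies the Tate conjecture, its Picard number is thus larger than that of $Z$. By Corollary \ref{every}, this obstruction disappears after blowing up one point of $Z$.
\end{example}

\end{document}
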